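\documentclass[11pt]{article}

\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[labelfont=bf, skip=6pt]{caption}
\usepackage[bookmarks=false]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\def\Bscr{\mathcal{B}}
\def\Pscr{\mathcal{P}}
\def\LP{\textnormal{LP}}

\begin{document}

\title{Disjoint paths with congestion two\\ in planar and minor-free graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a constant-factor approximation algorithm with congestion 2 for the maximum vertex-disjoint paths problem
in every proper minor-closed class of graphs.
The demands and the integral vertex capacities are arbitrary, and the guarantee is relative to the multiflow relaxation.
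Congestion 2 is best possible.
For vertex capacities, constant factors were known without congestion when the supply and demand edges together
form a planar or bounded-genus graph. For arbitrary demands, to our knowledge, no constant factor was known
with any constant congestion, even in planar graphs.

The special case of edge capacities proves a conjecture of Chekuri, Naves and Shepherd from 2013.
We also obtain a half-integral Erd\H{o}s--P\'osa theorem with a linear bound for vertex multicuts in minor-free graphs.
The proof is elementary and does not use the graph minor structure theorem.
Its main ingredient is a decomposition for flows that needs only a constant number of rounds,
in contrast to the logarithmic recursion of well-linked decompositions.
\end{abstract}

\section{Introduction}

Let $G=(V,E)$ be an undirected \emph{supply graph} with capacities $c\colon V\to\mathbb{Z}_{>0}$,
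and let $H=(V,D)$ be a \emph{demand graph}, which may have parallel edges.
We denote the ends of a demand $d\in D$ by $s_d$ and $t_d$, and the set of $s_d$-$t_d$-paths in $G$ by $\Pscr_d$.
The goal is to connect as many demands as possible.

\begin{definition}[routing, congestion]
A \emph{routing} consists of a set $J\subseteq D$ and one path $P_d\in\Pscr_d$ for each $d\in J$.
Its \emph{size} is $|J|$.
It has \emph{congestion} $\gamma$ if every vertex $v$ lies on at most $\gamma\, c(v)$ of these paths.
\end{definition}

Unit capacities and congestion 1 give the maximum vertex-disjoint paths problem.
The standard upper bound is the value of the multiflow relaxation, which we denote by $\LP$:
\begin{equation}\label{eq:lp}
\max\left\{\sum_{d\in D}\sum_{P\in\Pscr_d}x_{d,P} \ :\
\sum_{P\in\Pscr_d}x_{d,P}\le 1\ (d\in D),\ \
\sum_{d\in D}\sum_{P\in\Pscr_d:\,v\in P}x_{d,P}\le c(v)\ (v\in V),\ \ x\ge 0\right\}.
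\end{equation}

Schlomberg, Thiele and Vygen~\cite{STV} showed how to route $\Omega(\LP)$ demands on vertex-disjoint paths if $G+H$
is planar or embedded in a fixed orientable surface.
This assumption restricts the demands severely, but it cannot simply be dropped.
If only $G$ is planar, the integrality gap of \eqref{eq:lp} can be $\Omega(\sqrt{|V|})$~\cite{GVY},
and the problem is hard to approximate even in grids~\cite{CKN}.
The known gap examples rely on the fact that disjoint paths cannot cross, and they collapse when congestion 2 is allowed.

Our main result shows that congestion 2 removes the need for any assumption on the demands.
It also removes the need for an embedding.

\begin{theorem}\label{thm:main}
Let $h\ge 4$ and $\alpha_h:=2^{15}h^7(8h)^h$.
Given an instance whose supply graph has no $K_h$ minor, one can compute in polynomial time
a routing with congestion $2$ and size at least $\LP/\alpha_h$.
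\end{theorem}

For planar graphs we can take $h=5$.
Doubling all capacities at most doubles $\LP$, so the routing is also within a factor $2\alpha_h$
of the largest routing with congestion 2.

Much more was known when the capacities are on the edges.
For planar $G$, Chekuri, Khanna and Shepherd~\cite{CKS09} obtained a constant factor with congestion 4,
and S\'eguin-Charbonneau and Shepherd~\cite{SS} reduced the congestion to 2.
Chekuri, Naves and Shepherd~\cite{CNS} conjectured that every proper minor-closed class admits a constant factor
with constant congestion, and they proved this for clique-sums of bounded-genus graphs.
Theorem~\ref{thm:main} implies their conjecture with the smallest possible congestion:

\begin{corollary}\label{cor:edges}
Let $h\ge 4$. Given a graph without $K_h$ minor, integral edge capacities, and arbitrary demands,
one can compute in polynomial time a routing that exceeds no edge capacity by more than a factor $2$
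and whose size is at least $1/\alpha_h$ times the value of the edge-capacitated multiflow relaxation.
\end{corollary}

In general graphs the integrality gap is unbounded for every fixed congestion~\cite{And}.
Hence a minor-closed class has a bounded integrality gap with congestion 2 if and only if it is not the class of all graphs.

We also get an approximate min-max theorem.
A \emph{vertex multicut} is a set of vertices that meets every path in $\bigcup_{d\in D}\Pscr_d$.

\begin{corollary}\label{cor:ep}
Let $G$ have no $K_h$ minor, and let $H$ be arbitrary.
Let $\nu$ be the maximum number of demands that can be connected so that every vertex lies on at most two of the paths.
Then there is a vertex multicut of size at most $h^{O(h)}\nu$.
\end{corollary}

Every vertex multicut has size at least $\nu/2$, so for fixed $h$ the two quantities are within a constant factor of each other.

\subsection{Outline of the key technical ideas}

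The usual way to round \eqref{eq:lp} is the well-linked decomposition of Chekuri, Khanna and Shepherd~\cite{CKS05}.
It removes sparse cuts recursively until the terminals in each part are highly connected.
Each level of the recursion loses some flow, and the levels add up to a logarithmic factor.
The constant-factor algorithms for planar graphs avoid this with the Okamura--Seymour theorem,
which is specific to planar graphs with edge capacities.

We use exactly $h$ rounds of cutting.
In one round, each current part is cut into smaller parts by deleting vertices of small total capacity.
In each new part, a fixed fraction of the flow value can be sent from the terminals to a \emph{target set}.
The target set is either a single vertex or is adjacent to one connected set outside the new part.
Each round deletes much less capacity than the previous one, so it hardly damages the flows to the earlier target sets.
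In the end, the terminals of each part can send flow to $h$ target sets.
No part contains $h$ disjoint connected sets that each meet all its target sets, because these would give a $K_{h,h}$ minor.
This is the only place where the excluded minor is used.
The argument is a counterpart, for flows, of the decomposition of Klein, Plotkin and Rao~\cite{KPR} for distances.

Within a part, the flow to one target set is a single-commodity flow, so it can be made integral.
We obtain many \emph{spiders}, each consisting of $h$ paths from one terminal to the $h$ target sets.
Among any $h$ spiders, two must touch.
By Tur\'an's theorem, there are two families of disjoint paths in which a constant fraction of all pairs touch.
These contain a \emph{crossbar} whose size is linear in the flow value of the part.

It remains to connect the demands to the crossbar without raising the congestion to 3.
After doubling every vertex, the crossbar becomes a highly connected minor,
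and a contraction argument of Robertson and Seymour~\cite{RS} links terminals through such a minor by disjoint paths.
This fails only if a small cut separates the crossbar from the demands.
In that case we remove the cut and the component containing the crossbar, and we start again.
Every removed component meets all target sets, so there are fewer than $h$ failures.

\medskip
Section~\ref{sec:prelim} collects notation and standard facts.
Section~\ref{sec:decomposition} contains the decomposition, and Section~\ref{sec:crossbars} shows how to route through a crossbar.
We complete the proof of Theorem~\ref{thm:main} in Section~\ref{sec:routing}.
In Section~\ref{sec:applications} we derive the corollaries and discuss related work.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and normalization}

For a function $f$ and a set $A$ we write $f(A):=\sum_{a\in A}f(a)$.
For a vertex set $A$, let $N(A)$ be the set of vertices outside $A$ that have a neighbour in $A$.
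The function $A\mapsto|N(A)|$ is submodular, because $A\mapsto|A\cup N(A)|$ is a coverage function.
A vertex set is \emph{connected} if it is nonempty and induces a connected subgraph.
Two vertex sets \emph{touch} if they intersect or are joined by an edge.
We often identify a path with its vertex set, and a path may consist of a single vertex.

A \emph{flow} is a nonnegative combination of paths.
It is \emph{feasible} if, for every vertex $v$, the paths containing $v$ have total value at most $c(v)$.
So the paths of a feasible flow that meet a set $Z$ have total value at most $c(Z)$.

We normalize the instance as follows.
First, we reduce every capacity to at most $|D|$.
Second, for each end of each demand we attach a new leaf of capacity 1 to that end, and we move the end to the leaf.
Neither step changes $\LP$ or creates a $K_h$ minor, and a routing in the new instance yields one in the original instance
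with the same size and congestion.
Thus \emph{all terminals $s_d,t_d$ are distinct and have capacity~$1$}.
We call the vertices $s_d$ the \emph{sources}.
An optimum solution to \eqref{eq:lp} with polynomially many paths can be computed from the compact flow formulation.

\subsection{Linkable sets and highly connected subgraphs}

A vertex set $X$ is \emph{linkable} to a vertex set $T$ if there are $|X|$ vertex-disjoint paths from $X$ to $T$.
This can be tested by one maximum flow computation.

\begin{proposition}\label{prop:span}
Let $X$ be linkable to $T$.
Then there is a set $W$ of $|X|$ vertices that meets every path to $T$ starting in $X$,
and every path to $T$ starting in a vertex $x$ for which $X\cup\{x\}$ is not linkable to $T$.
\end{proposition}

\begin{proof}
The sets that are linkable to $T$ are the independent sets of a matroid~\cite{Per}.
The start vertices in question form the span of $X$, which has rank $|X|$. Now apply Menger's theorem.
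\end{proof}

\begin{proposition}[Mader~\cite{Mad}]\label{prop:mader}
Let $\kappa$ be a positive integer.
Every graph with average degree at least $4\kappa$ has a $\kappa$-connected subgraph.
\end{proposition}

As usual, a $\kappa$-connected graph has more than $\kappa$ vertices.
Such a subgraph can be found in polynomial time.
Split the graph along a separator with fewer than $\kappa$ vertices, keep the separator in both parts,
discard parts with at most $\kappa$ vertices, and recurse.
A $\kappa$-connected subgraph always survives in one part.
The sum of $|A|-\kappa+1$ over the current parts $A$ never increases, so the recursion has polynomial size.

\section{Decomposing a minor-free graph}\label{sec:decomposition}

\subsection{One round}

The following lemma holds in all graphs.

\begin{lemma}\label{lem:round}
Let $G'$ be a graph with capacities $c$, let $\pi\colon V(G')\to\mathbb{Q}_{\ge 0}$ with $\pi\le c$, and let $0<\delta\le\frac12$.
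In polynomial time one can compute a set $Z\subseteq V(G')$ with $c(Z)\le 2\delta\,\pi(V(G'))$,
a partition of $V(G')\setminus Z$ into parts with no edges between them, and for each part $U$ a set $T\subseteq U$ such that:
\begin{enumerate}[label=\textnormal{(\alph*)}]
\item\label{item:flow} there is a feasible flow in $G'[U]$ that sends $\delta\pi(v)$ units from every $v\in U$ to $T$;
\item\label{item:anchor} $|T|=1$, or there is a connected set $O\subseteq V(G')\setminus U$ in which every vertex of $T$ has a neighbour.
\end{enumerate}
\end{lemma}

\begin{proof}
We find the parts one by one.
Let $F$ be a connected component of what is left of $G'$. Neighbourhoods are taken in $F$.
We maintain sets $T\subseteq U\subseteq V(F)$, where $U$ is nonempty, and we write $O:=V(F)\setminus U$.
The invariants are:
\begin{itemize}
\item $c(N(U))\le 2\delta\pi(U)$;
\item either $O=\emptyset$ and $|T|=1$, or $O$ is connected and $T=N(O)$.
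\end{itemize}
In both cases $T$ is nonempty, $O\cup T$ is connected, and~\ref{item:anchor} holds.
Initially $U=V(F)$, and $T$ consists of an arbitrary vertex.

Suppose that~\ref{item:flow} fails.
By the max-flow min-cut theorem we find a set $Y\subseteq U$ with $c(Y)<\delta\pi(A\cup Y)$,
where $A$ is the set of vertices of $U\setminus Y$ that have no path to $T$ in $F[U]-Y$.
Since $\delta\pi(Y)\le\frac12c(Y)$, we have $c(Y)<2\delta\pi(A)$. In particular, $A\neq\emptyset$.
Moreover $A\cap T=\emptyset$, so $A$ has no neighbour in $O$, and therefore $N(A)\subseteq Y$.

Let $O'$ be the vertex set of the component of $F-A$ that contains $O\cup T$.
Set $U':=V(F)\setminus O'$ and $T':=N(O')$.
Then $A\subseteq U'\subseteq U\setminus T$ and $N(U')\subseteq N(A)$. Hence
\[
c(N(U'))\ \le\ c(Y)\ <\ 2\delta\pi(A)\ \le\ 2\delta\pi(U').
\]
So $U'$ and $T'$ satisfy the invariants, and we continue with them.

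As $U$ shrinks in every step, we eventually reach a pair $U,T$ that satisfies~\ref{item:flow}.
We make $U$ a part, add $N(U)$ to $Z$, and delete $U\cup N(U)$ from the graph.
No remaining vertex is adjacent to $U$, so there are no edges between different parts.
Summing the first invariant over all parts gives the bound on $c(Z)$.
\end{proof}

\subsection{The Decomposition Lemma}

From now on let $\eta:=\frac1{8h}$ and $\epsilon:=\eta^h$.

\begin{lemma}[Decomposition Lemma]\label{lem:decomposition}
Let $G$ have no $K_h$ minor.
In polynomial time one can compute pairwise disjoint vertex sets, called \emph{pieces},
and for each piece $U$ sets $T_1,\dots,T_h\subseteq U$, a set $D_U$ of demands with both ends in $U$,
and numbers $y_d>0$ for $d\in D_U$, such that $\sum_U y(D_U)\ge\frac12\LP$ and every piece $U$ has the following properties.
\begin{enumerate}[label=\textnormal{(P\arabic*)}]
\item\label{P1} There is a feasible flow in $G[U]$ that sends $y_d$ units from $s_d$ to $t_d$ for all $d\in D_U$.
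\item\label{P2} For each $i$ there is a feasible flow in $G[U]$ that sends $\epsilon y_d$ units from $s_d$ to $T_i$ for all $d\in D_U$.
\item\label{P3} There are no $h$ pairwise disjoint connected subsets of $U$ that each meet all of $T_1,\dots,T_h$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $f_0$ be an optimum solution to \eqref{eq:lp}, viewed as a feasible flow, and let $x_d$ be the amount that it sends for demand $d$.
Put $\pi(s_d):=x_d$ for $d\in D$, and $\pi(v):=0$ for all other vertices. Then $\pi\le c$ and $\pi(V)=\LP$.

We start with the single part $V$.
In round $i=1,\dots,h$ we apply Lemma~\ref{lem:round} with $\delta=\eta^i$ to $G[U]$ for every current part $U$,
and we replace $U$ by the resulting parts.
Let $Z_i$ be the union of the sets deleted in round $i$, and let $f_i$ be the sum of the flows from
Lemma~\ref{lem:round}\,\ref{item:flow} in this round.
These flows lie in disjoint parts, so $f_i$ is feasible.
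Write $Z_{>i}:=Z_{i+1}\cup\dots\cup Z_h$ and $Z:=Z_{>0}$.
Since $c(Z_i)\le 2\eta^i\LP$, we have
\begin{equation}\label{eq:tail}
c(Z_{>i})\ \le\ 4\eta^{i+1}\LP \qquad (i=0,\dots,h-1).
\end{equation}

The pieces are the parts after round $h$.
They partition $V\setminus Z$, and no edge joins two of them.
For a piece $U$ let $V=U^0\supseteq U^1\supseteq\dots\supseteq U^h=U$ be the parts that contain it.
Let $T^i$ be the set that Lemma~\ref{lem:round} provides for $U^i$, and define $T_i:=T^i\cap U$.

For $i=0,\dots,h$ let $a_{i,d}$ be the amount that $f_i$ sends from $s_d$ along paths that avoid $Z$, and set
\[
y_d\ :=\ \min_{0\le i\le h}\ \eta^{-i}a_{i,d}.
\]
Let $D_U$ consist of the demands $d$ with $s_d\in U$ and $y_d>0$.
A path that avoids $Z$ lies in a single piece.
Hence \ref{P1} and \ref{P2} follow by keeping only the paths of $f_0,\dots,f_h$ that avoid $Z$ and scaling them down.

Next we bound the loss.
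If $s_d\in Z$, then $y_d=a_{0,d}=0$.
If $s_d\notin Z$, then $f_i$ sends exactly $\eta^ix_d$ units from $s_d$, for every $i$. Therefore
\[
\sum_{d\in D}(x_d-y_d)\ \le\ \sum_{d\in D}(x_d-a_{0,d})
+\sum_{i=1}^h\eta^{-i}\sum_{d:\,s_d\notin Z}\left(\eta^ix_d-a_{i,d}\right).
\]
The paths of $f_i$ avoid $Z_1,\dots,Z_i$, so those that meet $Z$ have total value at most $c(Z_{>i})$.
As $Z_{>h}=\emptyset$, inequality \eqref{eq:tail} shows that the right-hand side is at most
\[
\sum_{i=0}^{h-1}\eta^{-i}c(Z_{>i})\ \le\ 4h\eta\,\LP\ =\ \tfrac12\LP.
\]

Finally, suppose that $C_1,\dots,C_h\subseteq U$ are disjoint connected sets that each meet all of $T_1,\dots,T_h$.
Then no $T^i$ is a single vertex.
By Lemma~\ref{lem:round}\,\ref{item:anchor}, for each $i$ there is a connected set $O_i\subseteq U^{i-1}\setminus U^i$
in which every vertex of $T_i$ has a neighbour.
The sets $O_1,\dots,O_h,C_1,\dots,C_h$ are pairwise disjoint, and every $O_i$ is adjacent to every $C_j$.
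So $G$ has a $K_{h,h}$ minor and hence a $K_h$ minor. This contradiction proves~\ref{P3}.
\end{proof}

\section{Routing through a crossbar}\label{sec:crossbars}

In this section $F$ is an arbitrary graph with unit capacities, and $k$ is a positive integer.

\subsection{Crossbars and free sets}

\begin{definition}[crossbar]\label{def:crossbar}
A \emph{$k$-crossbar} in $F$ consists of a family $\Bscr$ of connected vertex sets, called \emph{bags},
and a graph $\Gamma$ with vertex set $\Bscr$ such that:
\begin{itemize}
\item $\Bscr$ is divided into two classes, each consisting of pairwise disjoint bags;
\item any two bags that are adjacent in $\Gamma$ touch in $F$;
\item $\Gamma$ is $\kappa$-connected for a positive integer $\kappa$ with $\kappa^2\ge 12k|\Bscr|$.
\end{itemize}
The same vertex set may occur in both classes; it then counts as two bags.
\end{definition}

Since $|\Bscr|>\kappa$, we have $\kappa>12k$.
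A set of at most $6k$ vertices meets at most $12k$ bags, and deleting these from $\Gamma$ leaves a nonempty connected graph. Hence:
\begin{equation}\label{eq:onecomponent}
\text{if $|Y|\le 6k$, then some bag avoids $Y$, and all such bags lie in one component of $F-Y$.}
\end{equation}
Any vertex set $C$ is a union of components of $F-N(C)$. So \eqref{eq:onecomponent} implies:
\begin{equation}\label{eq:allbags}
\text{if $C$ contains a bag and $|N(C)|\le 6k$, then $C$ contains every bag that avoids $N(C)$.}
\end{equation}

\begin{definition}[side, free, tight]
Let $X\subseteq V(F)$. An \emph{$X$-side} is a set $C\subseteq V(F)\setminus X$ that contains a bag.
The set $X$ is \emph{free} if $|N(C)|\ge|X|$ for every $X$-side $C$.
An $X$-side $C$ is \emph{tight} if $|N(C)|=|X|$.
\end{definition}

\begin{lemma}\label{lem:tight}
Let $X$ be free and $|X|\le 2k$.
Then there is a tight $X$-side $C_X$ that is contained in every tight $X$-side, and it can be computed in polynomial time.
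For every $x\in C_X$, the set $X\cup\{x\}$ is free.
\end{lemma}

\begin{proof}
By \eqref{eq:onecomponent}, the set $V(F)\setminus X$ is an $X$-side. It is tight because its neighbours lie in $X$ and $X$ is free.

Let $C$ and $C'$ be tight $X$-sides.
By \eqref{eq:onecomponent} some bag avoids $N(C)\cup N(C')$, and by \eqref{eq:allbags} this bag lies in $C\cap C'$.
So both $C\cap C'$ and $C\cup C'$ are $X$-sides. Submodularity gives
\[
|N(C\cap C')|\ \le\ |N(C)|+|N(C')|-|N(C\cup C')|\ \le\ |X|,
\]
so $C\cap C'$ is tight. Thus the intersection $C_X$ of all tight $X$-sides is a tight $X$-side.

For each bag $B$ that avoids $X$, one minimum cut computation finds the smallest set $C$ that minimizes $|N(C)|$
subject to $B\subseteq C\subseteq V(F)\setminus X$.
All these sets are tight $X$-sides, and $C_X$ is the smallest of them.

Finally, let $x\in C_X$.
Every $(X\cup\{x\})$-side is an $X$-side that does not contain $C_X$.
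Hence it is not a tight $X$-side, and so it has at least $|X|+1$ neighbours.
\end{proof}

\subsection{Linking a free set}

The next lemma is an algorithmic variant of a linkage theorem of Robertson and Seymour~\cite[(5.3)]{RS} for clique minors,
which Bollob\'as and Thomason~\cite{BT} extended to dense minors.
We prove it in the form that we need.

\begin{lemma}\label{lem:linking}
Suppose we are given a $k$-crossbar in $F$ whose bags are pairwise disjoint, and a free set $X$ of $2k$ vertices that is partitioned into pairs.
Then we can compute in polynomial time $k$ vertex-disjoint paths that connect these pairs.
\end{lemma}

\begin{proof}
Suppose that $F$ has an edge $uv$ whose ends lie in the same bag and both belong to $C_X$.
We contract this edge.
The images of the bags form a $k$-crossbar with the same graph $\Gamma$, and $X$ is not affected because $u,v\notin X$.

We claim that $X$ remains free.
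Otherwise the contracted graph has an $X$-side with fewer than $2k$ neighbours.
Its preimage $C$ is an $X$-side in $F$ and has at most one more neighbour.
Since $X$ is free in $F$, the set $C$ is tight, and both $u$ and $v$ belong to $N(C)$.
But then $u\in C_X\subseteq C$ by Lemma~\ref{lem:tight}, contradicting $u\in N(C)$.

We repeat this step, recomputing $C_X$ each time, until no such edge is left.
Vertex-disjoint paths in the contracted graph extend to vertex-disjoint paths in the original graph,
so it suffices to consider the contracted graph, which we again call $F$.

At most $2k$ bags meet $N(C_X)$; call them \emph{lost}.
All other bags lie in $C_X$ by \eqref{eq:allbags}, so each of them is now a single vertex.
Let $R$ be the set of these vertices. Then $|R|>2k$, and $\Gamma$ without the lost bags is a subgraph of $F[R]$.

There are $2k$ vertex-disjoint paths from $X$ to $R$.
Indeed, otherwise a set $Y$ of fewer than $2k$ vertices meets all paths from $X$ to $R$.
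The component of $F-Y$ containing any vertex of $R\setminus Y$ is then an $X$-side with fewer than $2k$ neighbours, which is impossible.
We shorten the paths so that each meets $R$ only in its last vertex.

It remains to connect these last vertices in pairs within $R$.
Let $m:=|\Bscr|$. We treat the pairs one after the other, using at most $2m/\kappa$ inner vertices for each.
When we treat a pair $a,b$, we must avoid the lost bags, the other last vertices, and the inner vertices used so far.
The number of these vertices of $\Gamma$ is at most
\[
4k+\frac{2km}{\kappa}\ \le\ \frac{6km}{\kappa}\ \le\ \frac{\kappa}{2},
\]
where we used $m>\kappa$ and $\kappa^2\ge 12km$.
The graph $\Gamma$ contains $\kappa$ internally disjoint $a$-$b$-paths.
At least $\kappa/2$ of them avoid the forbidden vertices, and one of these has at most $2m/\kappa$ inner vertices.
So a shortest $a$-$b$-path in $\Gamma$ that avoids the forbidden vertices is as required.
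\end{proof}

\subsection{The Crossbar Lemma}

We now return to crossbars whose two classes may overlap.

\begin{lemma}[Crossbar Lemma]\label{lem:crossbar}
Suppose we are given a $k$-crossbar in $F$ and a set of demands whose terminals are distinct vertices of $F$.
Then we can compute in polynomial time one of the following:
\begin{enumerate}[label=\textnormal{(\alph*)}]
\item\label{item:route} a routing in $F$ with congestion $2$ and size $k$;
\item\label{item:separate} a set $Y$ of at most $2k$ vertices and a component $C$ of $F-Y$ such that
$C$ contains every bag that avoids $Y$, and no demand has both ends in $C$.
\end{enumerate}
\end{lemma}

\begin{proof}
We maintain a set $J$ of demands such that $X_1:=\{s_d:d\in J\}$ and $X_2:=\{t_d:d\in J\}$ are both free, starting with $J=\emptyset$.
While $|J|<k$ and there is a demand $d$ with $s_d\in C_{X_1}$ and $t_d\in C_{X_2}$, we add $d$ to $J$.
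Both sets remain free by Lemma~\ref{lem:tight}.

Suppose the procedure stops with $|J|<k$.
Let $Y:=N(C_{X_1})\cup N(C_{X_2})$; then $|Y|\le 2k$.
By \eqref{eq:onecomponent}, one component $C$ of $F-Y$ contains all bags that avoid $Y$.
By \eqref{eq:allbags} these bags lie in $C_{X_1}\cap C_{X_2}$, and hence so does $C$.
Since the procedure stopped, no demand has both ends in $C$. This is outcome~\ref{item:separate}.

Now suppose that $|J|=k$.
Let $\hat F$ be the graph on $V(F)\times\{1,2\}$ in which distinct vertices $(u,i)$ and $(v,j)$ are adjacent
if $u=v$ or $uv$ is an edge of $F$.
For $j=1,2$, replace each bag $B$ in class $j$ by $B\times\{j\}$.
This gives a $k$-crossbar in $\hat F$ with pairwise disjoint bags.
We claim that
\[
\hat X\ :=\ (X_1\times\{1\})\cup(X_2\times\{2\})
\]
is free in $\hat F$.

Suppose that $\hat C$ is an $\hat X$-side with $|N(\hat C)|<2k$, and let $C$ be its projection to $V(F)$.
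The set $N(\hat C)\cup((X_1\cup X_2)\times\{1,2\})$ has fewer than $6k$ vertices.
By \eqref{eq:onecomponent} some bag avoids this set, and by \eqref{eq:allbags} that bag lies in $\hat C$.
Its projection is a bag in $F$ that lies in $C$ and avoids $X_1\cup X_2$.
Thus, for $j=1,2$, the set $C\setminus X_j$ is an $X_j$-side in $F$, and so it has at least $k$ neighbours.
For each such neighbour $v$, the vertex $(v,j)$ is adjacent to a vertex of $\hat C$.
It does not belong to $\hat C$, because $v\notin C$ or $v\in X_j$.
Hence $|N(\hat C)|\ge 2k$, a contradiction.

Lemma~\ref{lem:linking} now yields vertex-disjoint paths in $\hat F$ from $(s_d,1)$ to $(t_d,2)$ for all $d\in J$.
Their projections contain $s_d$-$t_d$-paths in $F$, and every vertex of $F$ lies on at most two of them.
This is outcome~\ref{item:route}.
\end{proof}

\section{Rounding the multiflow}\label{sec:routing}

\subsection{Routing within one piece}

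\begin{lemma}\label{lem:piece}
Given a piece $U$ as in Lemma~\ref{lem:decomposition}, we can compute in polynomial time a routing in $G[U]$
with congestion $2$ and size at least $\epsilon\, y(D_U)/(2^{14}h^7)$.
\end{lemma}

\begin{proof}
We first pass to unit capacities.
Let $F$ arise from $G[U]$ by replacing every vertex $v$ by a clique on $c(v)$ copies and joining all copies of adjacent vertices.
This graph has polynomial size, and each terminal has exactly one copy.
We replace each $T_i$ by the set of all copies of its elements.
Spreading the flow evenly over the copies shows that \ref{P1} and \ref{P2} hold in $F$ with unit capacities.
Sets that do not touch in $F$ have disjoint projections to $U$, so \ref{P3} implies:
\begin{enumerate}[label=\textnormal{(P3$'$)}]
\item\label{P3p} Among any $h$ connected sets in $F$ that each meet all of $T_1,\dots,T_h$, two touch.
\end{enumerate}
A routing with congestion 2 in $F$ projects to a routing with congestion 2 in $G[U]$.

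Define
\[
k:=\left\lfloor\frac{\epsilon\, y(D_U)}{2^{13}h^7}\right\rfloor,\qquad n:=2^{11}h^6k,\qquad \kappa:=2^8h^3k.
\]
If $D_U=\emptyset$, there is nothing to do.
If $D_U\ne\emptyset$ and $k=0$, it suffices to route one demand, which is possible by~\ref{P1}.
So let $k\ge1$. It suffices to route $k$ demands. Note that
\begin{equation}\label{eq:mass}
\epsilon\, y(D_U)\ \ge\ 4hn.
\end{equation}

We make at most $h$ attempts, in graphs $F=F_1\supseteq F_2\supseteq\cdots$.
Attempt $j$ either routes $k$ demands, or it finds a set $Y_j\subseteq V(F_j)$ and a component $C_j$ of $F_j-Y_j$ such that
\begin{equation}\label{eq:failure}
|Y_j|\le 2k,\qquad\text{$C_j$ meets all of $T_1,\dots,T_h$,}\qquad\text{no $d\in D_U$ has both ends in $C_j$.}
\end{equation}
In the latter case we set $F_{j+1}:=F_j-Y_j-C_j$.
No vertex of $F_{j+1}$ is adjacent to $C_j$, so the sets $C_1,C_2,\dots$ pairwise do not touch.
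By \ref{P3p}, one of the first $h$ attempts must succeed.

It remains to describe attempt $j\le h$.
Let $Y:=Y_1\cup\dots\cup Y_{j-1}$, so $|Y|\le 2hk$.
Each of $C_1,\dots,C_{j-1}$ is a component of $F-Y$. Together with \eqref{eq:failure}, this has two consequences:
\begin{itemize}
\item every path in $F$ that starts in $F_j$ and leaves $F_j$ meets $Y$;
\item if $d\in D_U$ and $s_d\notin V(F_j)$, then every $s_d$-$t_d$-path in $F$ meets $Y$.
\end{itemize}

\medskip\noindent
\emph{Step 1: finding $n$ spiders.}
Starting with $X=\emptyset$, we add sources of demands in $D_U$ that lie in $F_j$ to $X$, one at a time,
subject to the condition that $X$ is linkable in $F_j$ to $T_i\cap V(F_j)$ for every $i$.
We stop when $|X|=n$ or no source can be added.

Suppose that we stop with $|X|<n$.
For each $i$, let $W_i$ be the set that Proposition~\ref{prop:span} provides for $X$ and $T_i\cap V(F_j)$ in $F_j$.
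For every $d\in D_U$ with $s_d\in V(F_j)$ there is an index $i$ such that all paths from $s_d$ to $T_i$ in $F$ meet $W_i\cup Y$.
By \ref{P2},
\[
\epsilon\sum_{d\in D_U:\,s_d\in V(F_j)}y_d\ \le\ \sum_{i=1}^h|W_i\cup Y|\ \le\ h(n+2hk).
\]
By \ref{P1}, the other demands in $D_U$ have total $y$-value at most $|Y|\le 2hk$.
Hence $\epsilon\,y(D_U)\le hn+2h^2k+2hk<4hn$, which contradicts \eqref{eq:mass}.

So $|X|=n$. For each $i$ we compute vertex-disjoint paths $P_i(s)$ in $F_j$ from the vertices $s\in X$ to $T_i$.
The \emph{spider} of $s$ is $P_1(s)\cup\dots\cup P_h(s)$, and these $h$ paths are its \emph{legs}.
Every spider is connected and meets all of $T_1,\dots,T_h$. Every vertex lies in at most $h$ spiders.

\medskip\noindent
\emph{Step 2: finding a crossbar.}
Consider the graph on $X$ in which two sources are adjacent if their spiders touch.
By \ref{P3p} it has no stable set of size $h$.
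By Tur\'an's theorem its average degree is at least $\frac{n}{h-1}-1\ge\frac{n}{2h}$.
So there are at least $n^2/(2h)$ ordered pairs $(s,s')$ whose spiders touch.
Hence there are indices $i$ and $i'$, possibly equal, such that $P_i(s)$ touches $P_{i'}(s')$ for at least $n^2/(2h^3)$ pairs $(s,s')$.

Form the bipartite graph with the paths $P_i(s)$, $s\in X$, on one side and the paths $P_{i'}(s)$, $s\in X$, on the other side,
in which touching paths on different sides are adjacent.
It has $2n$ vertices and average degree at least $n/(2h^3)=4\kappa$.
By Proposition~\ref{prop:mader} we find a $\kappa$-connected subgraph $\Gamma$.
Since
\[
\kappa^2\ =\ 32kn\ \ge\ 12k\,|V(\Gamma)|,
\]
the vertices of $\Gamma$ are the bags of a $k$-crossbar in $F_j$.

\medskip\noindent
\emph{Step 3: routing or separating.}
We apply Lemma~\ref{lem:crossbar} to $F_j$, this crossbar, and the demands in $D_U$ that have both ends in $F_j$.
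In outcome~\ref{item:route} we are done.
In outcome~\ref{item:separate}, let $Y_j$ and $C_j$ be the set and the component that it returns.
The bags are legs of more than $\kappa/2$ different spiders, and $Y_j$ meets at most $2hk<\kappa/2$ spiders.
So some spider avoids $Y_j$ and has a bag as one of its legs.
This spider lies in $C_j$. Therefore $C_j$ meets all of $T_1,\dots,T_h$, and \eqref{eq:failure} holds.
\end{proof}

\subsection{Approximation guarantee (Proof of Theorem~\ref{thm:main})}

We normalize the instance as in Section~\ref{sec:prelim}, apply the Decomposition Lemma, and then apply Lemma~\ref{lem:piece} to every piece.
The pieces are pairwise disjoint, so the union of the resulting routings has congestion 2. Its size is at least
\[
\frac{\epsilon}{2^{14}h^7}\sum_U y(D_U)\ \ge\ \frac{\LP}{2^{15}h^7(8h)^h}\ =\ \frac{\LP}{\alpha_h}.
\]
Every step takes time polynomial in the input size and $h$. This proves Theorem~\ref{thm:main}.\qed

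\section{Applications and Related Work}\label{sec:applications}

\subsection{Related work on disjoint paths}

Table~\ref{table:overview} compares Theorem~\ref{thm:main} with the earlier bounds known to us.

\begin{table}[htb]
\centering
\small
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|l||l|l||l|}
\hline
Assumption & Edge capacities & Vertex capacities & This paper \\
\hline
$G+H$ planar & $O(1)$, $1$ \cite{HMMSV,GKS} & $O(1)$, $1$ \cite{STV} & \\
$G+H$ of bounded genus & $O(1)$, $1$ \cite{HMMV} & $O(1)$, $1$ \cite{STV} & \\
$G$ planar & $O(1)$, $2$ \cite{SS} & polylog, $O(1)$ \cite{CKS05} & \boldmath$O(1)$, $2$ \\
$G$ of bounded genus & $O(1)$, $O(1)$ \cite{CNS} & polylog, $O(1)$ \cite{CE} & \boldmath$O(1)$, $2$ \\
$G$ without $K_h$ minor & polylog, $2$ \cite{CL} & polylog, $O(1)$ \cite{CE} & \boldmath$O(1)$, $2$ \\
\hline
\end{tabular}
\caption{Each entry gives an approximation factor relative to the multiflow relaxation, followed by the congestion.
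The first two rows refer to unit capacities, and genus means orientable genus.
The last column holds for both edge and vertex capacities.
The results of \cite{CL} and \cite{CE} hold in all graphs.\label{table:overview}}
\end{table}

If $G+H$ is planar, a demand edge together with its path forms a cycle in the plane, and these cycles can be uncrossed.
In this setting Schlomberg, Thiele and Vygen~\cite{STV} obtained a $(3+\epsilon)$-approximation for any fixed $\epsilon>0$,
and Schlomberg~\cite{Sch} bounded the integrality gap by less than $3.5$.
These constants are far smaller than $\alpha_5$ and need no congestion, so Theorem~\ref{thm:main} does not supersede them.
For edge capacities, constant factors without congestion are also known in graphs of bounded treewidth~\cite{CNS,EMPR}.

Several ideas in our proof have predecessors.
The alternative between sending flow from the terminals to a root set and finding a sparse cut is central to \cite{CKS09} and \cite{CNS}.
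Extracting a $K_{h,h}$ minor from nested rounds of cutting is due to Klein, Plotkin and Rao~\cite{KPR}, whose rounds cut along breadth-first layers.
Chang~\cite{Cha} studied expander decompositions of minor-free networks by other methods.
Two families of disjoint paths with many intersections appear in the grid-like minors of Reed and Wood~\cite{RW}
and in the proof of the linear grid theorem by Kawarabayashi and Kobayashi~\cite{KK}.
Edwards, Muzi and Wollan~\cite{EMW} split vertices in order to route half-integrally through a bramble.
The new part is the Decomposition Lemma, together with its use to build crossbars of linear size for arbitrary capacities.

\subsection{Edge capacities and larger capacities}

\begin{proof}[Proof of Corollary~\ref{cor:edges}]
Subdivide every edge by a new vertex that receives the capacity of this edge, and give every original vertex capacity $|D|$.
Since $h\ge 4$, this creates no $K_h$ minor.
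The LP \eqref{eq:lp} of the new instance is the edge-capacitated relaxation of the old one.
Now apply Theorem~\ref{thm:main}.
\end{proof}

No capacity needs to be exceeded unless some capacity equals 1:

\begin{corollary}
If $G$ has no $K_h$ minor and all capacities are at least $2$, one can compute in polynomial time
a routing with congestion $1$ and size at least $\LP/(3\alpha_h)$.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:main} to the capacities $\lfloor c(v)/2\rfloor\ge c(v)/3$.
This reduces the LP value by at most a factor 3.
\end{proof}

\subsection{Multicuts and the Erd\H{o}s--P\'osa property}

In the terminology of \cite{STV}, a \emph{$D$-cycle} is a cycle in $G+H$ with exactly one demand edge,
and a vertex multicut is a transversal of the $D$-cycles.
If only $G$ is planar, the $D$-cycles do not have the Erd\H{o}s--P\'osa property~\cite{GVY}.
Corollary~\ref{cor:ep} says that they have the half-integral version of this property, with a linear bound, whenever $G$ excludes a fixed minor.

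To prove it we round the dual LP in the standard way; see \cite{KPR,TV} for the edge version.
We use the following theorem of Abraham et al.~\cite{AGGNT}.
For every graph without $K_h$ minor with positive edge lengths, and every $\Delta>0$, there is a random partition of the vertex set such that
any two vertices in the same part have distance at most $\Delta$, and
every ball of radius $r$ meets more than one part with probability $O(hr/\Delta)$.

\begin{proof}[Proof of Corollary~\ref{cor:ep}]
We may assume that $h\ge 4$ and that some demand can be connected.
Consider \eqref{eq:lp} with unit capacities; then $\LP\ge 1$, and the constraints for $d\in D$ are redundant.
Take an optimum dual solution and raise all its entries by $1/|V|$.
This gives $z\colon V\to\mathbb{R}_{>0}$ with $z(V)\le 2\LP$ and $z(P)\ge1$ for all $P\in\bigcup_{d\in D}\Pscr_d$.

Subdivide every edge $uv$, and give the two halves the lengths $z(u)/2$ and $z(v)/2$.
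Choose a random partition as above with $\Delta=\frac12$.
Let $M$ consist of all $v\in V$ for which $z(v)\ge\frac12$ or the ball of radius $z(v)/2$ around $v$ meets more than one part.
The expected size of $M$ is $O(h)\,z(V)$.

Suppose that a path in $\Pscr_d$ avoids $M$.
The balls of consecutive vertices on this path intersect, so $s_d$ and $t_d$ lie in the same part.
But their distance is at least $1-z(s_d)/2-z(t_d)/2>\frac12$, a contradiction.
Hence $M$ is always a vertex multicut, and some outcome has size $O(h)\,\LP$.
Finally, $\LP\le\alpha_h\nu$ by Theorem~\ref{thm:main}.
\end{proof}

\section{Conclusion}

With congestion 2, the multiflow relaxation of the maximum disjoint paths problem has a constant integrality gap
in every proper minor-closed class, for edge and vertex capacities and arbitrary demands.
The congestion cannot be lowered, and the result does not extend to the class of all graphs.

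Two questions remain.
First, our factor is $h^{O(h)}$, because each round of the decomposition must cut much less than the previous one;
a factor polynomial in $h$ seems plausible.
Second, we maximize the number of connected demands and do not handle weights,
since the flow that the decomposition discards may carry most of the weight.
Constant factors for weighted demands are known if $G+H$ is planar or has bounded genus~\cite{STV},
and for edge capacities if $G$ is outerplanar~\cite{NSX}.
We do not know such a result for planar supply graphs with arbitrary demands and constant congestion.

\end{document}
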